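\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\cO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\B}{\mathbb B}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\word}{w-ord}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Paragraph}[Theorem]{}

\title[Stratification and simplification on excellent schemes]{Stratification and simplification of the singular locus on excellent regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

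\begin{document}
\begin{abstract}
Bravo and Villamayor proved that, on a smooth variety over a perfect field, the order of an elimination algebra does not depend on the projection that defines it. They deduced a smooth stratification of the singular locus and a reduction to the monomial case. We extend these three results to all excellent regular schemes of finite dimension. This includes mixed characteristic, where the projections need not exist. The main step is to represent the highest multiplicity locus of a subscheme of any codimension by a Rees algebra.
\end{abstract}
\maketitle
\tableofcontents

\part*{Introduction}

Constructive resolution in characteristic zero has two steps. In Step A one stratifies the singular locus by orders computed in successive dimensions, and blows up the worst stratum until the problem is monomial. Step B resolves the monomial problem. The induction in Step A uses hypersurfaces of maximal contact, which may not exist in other characteristics.

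\medskip
{\bf Elimination over a perfect field.} Villamayor \cite{V1} replaced maximal contact by transversal projections and elimination algebras. The Main Theorem of Bravo and Villamayor \cite[Theorem 10.1]{BV} concerns a differential Rees algebra on a smooth variety over a perfect field, from which $m$ variables are eliminated. It says that the order of the resulting algebra is independent of the projection, also after permissible blow-ups. This gives a smooth stratification \cite[Theorem 13.1]{BV} and a reduction to the monomial case (\cite[Part 5]{BV}, \cite{V2}).

\medskip
{\bf Later work.} Over perfect fields, canonical representatives of Rees algebras are studied in \cite{BGV}, following Hironaka \cite{Hi}, and the multiplicity of a variety is represented by a Rees algebra in \cite{V3}. The order of the elimination algebra has been related to arcs \cite{BEP} and to the asymptotic Samuel function \cite{BBE}. For the monomial case see \cite{BeV}, \cite{KM}. Abad \cite{Ab} developed differential methods over imperfect fields. For excellent schemes, resolution is proved in dimensions two and three in \cite{CJS}, \cite{CP}. Resolution theorems in positive characteristic were announced in 2026; see \cite{PS}, in particular its Remark 2, and \cite{Ti}. We do not use them.

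\medskip
{\bf The aim of this paper.} We remove the base field from the theory of \cite{BV}. On any excellent regular scheme $V$ of finite dimension we prove the following.
\begin{enumerate}
\item[1.] The highest multiplicity locus of a subscheme of pure codimension is represented, along all permissible blow-ups, by a canonical Rees algebra (Theorem \ref{rep}).
\item[2.] A Rees algebra, differential or not, has an order in codimension $m$ that is defined without projections. It equals the order of the elimination algebra whenever there is one. The maximum of its satellite function does not increase, and the maximum locus is represented by a Rees algebra of higher codimensional type (Main Theorem \ref{main}).
\item[3.] The singular locus has a canonical upper semi-continuous stratification with regular strata. It is that of \cite{BV} when the latter is defined (Theorem \ref{strat}).
\item[4.] Resolution of Rees algebras on $V$ reduces to the monomial case (Theorem \ref{red}).
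\end{enumerate}
This is Step A. We do not resolve the monomial case, so we do not prove resolution of singularities.

\medskip
{\bf Arcs vs.\ projections.} The method of \cite{BV} is not available here. Derivations cannot differentiate with respect to a prime number $p$, and no smooth projection is transversal to the tangent cone of $p^2+x^3=0$. Instead we measure how long an arc stays in the highest multiplicity locus. Gabber's uniformization shows that this function of the arc comes from a line bundle on a blow-up of $V$. We construct enough sections of this bundle on each fiber, and a theorem of Witaszek then produces the Rees algebra.

The function on arcs is a form of the Nash multiplicity sequence \cite{LJ} and of the persistence in \cite{BEP}. Its definition below was suggested by Koll\'ar's Chow equations \cite{Ko}. In characteristic zero we use Villamayor's characteristic polynomials \cite{V3}, and the use of Witt vectors and $h$-descent follows \cite{BS}. The order in codimension $m$ is a mixed multiplicity in the sense of Teissier \cite{Te}.

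The paper has four parts. Part 1 fixes the language, and Part 2 proves the representation theorem. Part 3 contains the Main Theorem and the stratification. Part 4 treats the reduction to the monomial case and an arithmetic example.

\part{Rees algebras and arcs}

\section{Rees algebras and cycles}

Ambient schemes are Noetherian, separated, excellent and of finite dimension, and $V$ is regular. We work on one component at a time, so $V$ is taken integral.

\begin{Paragraph}{\bf Rees algebras.} Rees algebras are considered up to integral closure, which we denote by $\sim$. Thus we may write $\G\sim\cO_V[JW^b]$, and we assume $J\ne0$. Then $\Sing\G=\{x:\nu_x(J)\ge b\}$. The algebra generated by $\G$ and $\cH$ is $\G\odot\cH$. We say that $\G$ has (codimensional) {\em type $\ge m$} if, at every $x\in\Sing\G$, the initial forms of degree $b$ of $J$ generate an ideal of height $\ge m$. For differential algebras over a perfect field this is the condition $\tau\ge m$ of \cite{BV}.

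A {\em basic object} $(V,\G,E)$ includes a simple normal crossings divisor $E$, possibly empty. A blow-up is {\em permissible} if its center is regular, lies in $\Sing\G$ and has normal crossings with $E$. The transform is defined by $J\cO_{V'}=I(H)^bJ'$, and the exceptional divisor $H$ is added to $E$. A {\em local sequence} is a composition of permissible blow-ups and smooth morphisms. Two algebras are {\em weakly equivalent} if they have the same singular loci along all local sequences.
\end{Paragraph}

\begin{Paragraph}{\bf Cycles.} Cycles are effective and of pure codimension. We write $Z_P$ for a flat pull-back, and $e(\mathfrak a;Z)$ for the Samuel multiplicity, extended linearly in $Z$. The proper intersection of $Z$ with the zeros of a tuple $h$ is $Z\cdot h$. Its coefficients are Samuel multiplicities, so it depends only on the ideal $(h)$. Integral dependence ``on $Z$'' refers to the reduced support. For a local ring $P$ and indeterminates $\lambda$, put $P(\lambda)=P[\lambda]_{\m_PP[\lambda]}$.
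\end{Paragraph}

\begin{Paragraph}\label{tools}{\bf Results that we quote.}
\begin{enumerate}
\item[(a)] (Rees, B\"oger \cite[11.3.1, 11.3.2]{HS}.) Let $\mathfrak a\subset\mathfrak b\subset\sqrt{\mathfrak a}$ be ideals of a formally equidimensional local ring, with $\mathfrak a$ generated by part of a system of parameters. Then $\mathfrak a$ is a reduction of $\mathfrak b$ if and only if they have the same multiplicity at each minimal prime of $\mathfrak a$.
\item[(b)] (Dade, Orbanz, Hironaka--Schickhoff; see \cite{HIO}, \cite{V3}.) The multiplicity of a cycle $Z$ is upper semi-continuous. Suppose it is constant along a regular subscheme $Y\subset Z$. Then it does not increase on the strict transform under the blow-up of $Y$. If the residue field is infinite, $\operatorname{codim}(Y,Z)$ general elements of $I(Y)$ generate a reduction of $I(Y)$ on $Z$.
\item[(c)] A {\em cover} of an integral scheme $X$ is a finite family of dominant, generically finite morphisms of finite type $S\to X$, with $S$ integral and affine, such that every valuation centered on $X$ extends to one centered on some $S$. Given a proper closed subset of $X$, there is a cover by regular schemes on which its preimage is a simple normal crossings divisor (Gabber \cite[VII, 1.1]{ILO}). Given a cover, there is a normalized blow-up $X'\to X$ over which the strict transforms $S'$ are flat \cite[5.2.2]{RG}. They are then quasi-finite and jointly surjective.
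\item[(d)] (\cite[Theorem 4.1]{BS}.) On perfect schemes, sections of a line bundle satisfy descent for the perfections of $h$-covers.
\item[(e)] (Witaszek \cite[Theorem 1.2]{W}.) Let $X$ be proper over an excellent scheme. A line bundle on $X$ is relatively semiample if it is so on $X_{\mathbb Q}$ and is semiample on every fiber of positive characteristic.
\end{enumerate}
\end{Paragraph}

\section{Arcs and saturated Rees algebras}

\begin{Paragraph}\label{pres}{\bf Presentations.} Let $S$ be a regular local ring, dominant and essentially of finite type over $V$. A {\em presentation} of $S$ is a surjection $P\to S$ over $V$, with $P$ local and essentially smooth over $V$. Its kernel $I$ is generated by part of a regular system of parameters, which we may lengthen by adding variables. An injective local map $S\to S'$ lifts to an essentially smooth map of presentations $P\to P'$. Then $I'=(I,y')$, where $y'$ is part of a regular system of parameters of $P'/IP'$. Any two presentations of $S$ map in this way to a third.

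Let $Z$ be a prime cycle of codimension $c\ge1$, and write $I=(z_1,\dots,z_c,y_1,\dots,y_r)$. Put
$$\ell_i=y_i-\textstyle\sum_j\lambda_{ij}z_j,\qquad A=P(\lambda)/(I(Z),\ell),\qquad M_j=I^jA/I^{j+1}A.$$
The $M_j$ are torsion $S(\lambda)$-modules. For $P'$ we define $A'$ and $M'_j$ with the same $z$ and the additional elements $\ell'=y'-\lambda'z$.
\end{Paragraph}

\begin{Lemma}\label{bc}
If $M_0,\dots,M_{k-1}$ have projective dimension $\le1$, then $M_j'=M_j\otimes S'(\lambda,\lambda')$ for all $j\le k$.
\end{Lemma}

\begin{proof}
Put $\tilde A=A\otimes P'(\lambda,\lambda')$, so that $A'=\tilde A/(\ell')$ and $I'A'=IA'$. On $I^j\tilde A/I^{j+1}\tilde A$ the tuple $\ell'$ acts as $y'$, so its Koszul homology is $\operatorname{Tor}^{S(\lambda)}_*(M_j,S'(\lambda,\lambda'))$. For $j<k$ this vanishes in positive degrees, because $M_j$ is the cokernel of a square matrix with non-zero determinant. The same vanishing follows for $\tilde A/I^j\tilde A$ with $j\le k$. Hence $I^jA'=I^j\tilde A/\ell'I^j\tilde A$. Now reduce modulo $I'$.
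\end{proof}

\begin{Paragraph}\label{arcs}{\bf Arcs.} An {\em arc} is a dominant morphism $\xi:\Spec\cO\to V$, essentially of finite type, with $\cO$ a discrete valuation ring. We also write $\xi$ for the valuation. The numbers $\xi(\G)=\xi(J)/b$ determine $\G$. For a presentation $P\to\cO$, let $K$ be the kernel, let $u\in P$ lift a uniformizer, and put $K_t=(K,u^t)$. For a cycle $Z$ of positive codimension set
$$\phi_Z(\xi)=e(K;Z_P),\qquad \phi_Z(\xi,t)=e(K_t;Z_P).$$
For prime $Z$, the first number is the length of $M_j$ for $j\gg0$, since generic elements are superficial. By Lemma \ref{bc}, $\phi_Z$ is independent of the presentation. It is also {\em homogeneous}: an extension of $\cO$ multiplies it by the ramification index. Moreover $\phi_Z(\xi,t)$ is the value of $\phi_{Z\times0}$ at the arc $w=\lambda u^t$ of $V\times\mathbb A^1_w$. So it is homogeneous in $(\xi,t)$, and this defines it for rational $t>0$.

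Write $K=(y)$. The {\em generic arc} $\eta$ of $(\xi,t)$ has presentation $P(\lambda)$ and kernel $(y_i-\lambda_iu^t)$. It induces on $P$ the monomial valuation $\xi_t$ with $\xi_t(u)=1$ and $\xi_t(y_i)=t$. We have
\begin{equation}\label{gen}
\phi_Z(\eta,t)=\phi_Z(\xi,t),\qquad \xi_t(f)=\phi_{\operatorname{div}f}(\xi,t).
\end{equation}
The first equality holds because both arcs define the same $K_t$ in $P(\lambda)$. The second holds because the $y_i-\lambda_iu^t$ are generic elements of $K_t$. If $x$ is the center of $\xi$, then $\xi_t\le\xi$ and $\xi_1=\nu_x$ on $\cO_{V,x}$.
\end{Paragraph}

\begin{Definition}
A Rees algebra $\G$ is {\em saturated} if $\xi(\G)\ge t$ implies $\xi_t(\G)\ge t$, for all arcs $\xi$ and integers $t\ge1$.
\end{Definition}

This property is preserved by $\odot$ and by smooth pull-back.

\begin{Lemma}\label{sat}
{\rm(i)} If $\G$ is saturated, then $V(J)=\Sing\G$.

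{\rm(ii)} If $\G$ is saturated and $\cH$ is weakly equivalent to $\G$, then $\cH\subset\overline\G$. So a weak equivalence class has at most one saturated member.

{\rm(iii)} A differential Rees algebra on a smooth variety over a perfect field $k$ is saturated.
\end{Lemma}

\begin{proof}
(i) An arc centered at $x\in V(J)$ has an extension with $\xi(\G)\ge1$, and $\xi_1=\nu_x$.

(ii) Blow up the closed point of $\Spec P$, then the closed point of the strict transform of $V(K)$, and so on. The $i$-th point is singular for $\G$ exactly when $\xi_i(\G)\ge i$, and $\xi_i/i$ is non-increasing in $i$. These blow-ups spread out to a local sequence. Hence the condition $\xi_t(\G)\ge t$ depends only on the weak equivalence class; this is Hironaka's trick. So $\xi(\G)\ge t$ implies $\xi(\cH)\ge\xi_t(\cH)\ge t$. Apply this to all extensions of $\xi$.

(iii) Take for $P$ a local ring of $V\times_k\Spec\cO$. Taylor's formula gives $\xi_t(f)=\min_\alpha(\xi(D^\alpha f)+t|\alpha|)$.
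\end{proof}

\part{Representation of the multiplicity}

\section{The persistence of an arc}

In this part $Z$ is a cycle of codimension $c\ge1$ on $V$ whose multiplicity is everywhere at most $n$, where $n\ge1$.

\begin{Theorem}\label{rep}
There is a unique saturated Rees algebra $\G_Z$ with the following property: along every local sequence, the singular locus of the transform of $\G_Z$ is the set of $n$-fold points of the strict transform of $Z$. It has type $\ge c$.
\end{Theorem}

Uniqueness follows from Lemma \ref{sat}. The proof of existence ends in \ref{endrep}.

\begin{Paragraph}\label{slices}{\bf Curve sections.} Call an arc $\xi$ with center $x$ {\em ramified} if $\xi(\m_x)\ge2$ and its residue field is infinite. Every arc has a ramified extension. Let $\xi$ be ramified with $x\in Z$, and let $r=\dim Z_P-1$. A tuple $\ell=(\ell_1,\dots,\ell_r)$ in $K$ is {\em transversal} if $(\ell,u)$ is a reduction of $\m_P$ on $Z_P$. A general $\ell$ is transversal, because $u$ is a regular parameter of $P/\m_xP$.

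Let $\delta$ run over the valuations of the branches of the curve $Q=Z_P\cdot\ell$, normalized by $\delta(u)=1$. There are positive integers $\mu_\delta$ with $e(\mathfrak a;Q)=\sum\mu_\delta\,\delta(\mathfrak a)$ and $\sum\mu_\delta=\mult_xZ$. For general $\ell$ and all integers $t\ge1$,
\begin{equation}\label{sum}
\phi_Z(\xi,t)=\sum_\delta\mu_\delta\min(\delta(K),t).
\end{equation}
Indeed, $K$ cuts out a set of dimension $\le1$ in the fiber cone of $K_t$ on $Z_P$. So a general $\ell$ is part of a minimal reduction of $K_t$. Only finitely many distinct ideals $K_t$ occur on $Z_P$.

Define the {\em persistence} $\rho_Z(\xi)=\sup\{t:\phi_Z(\xi,t)=nt\}$, with $\sup\emptyset=0$. By (\ref{sum}) this set is an interval, and it is non-empty exactly when $x$ is an $n$-fold point. We have
\begin{equation}\label{max}
\rho_Z(\xi)\le\xi(I(Z)),\qquad \rho_Z(\xi)=\sup_{t>0}\big(\phi_Z(\xi,t)-(n-1)t\big).
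\end{equation}
For the inequality, a non-zero $h\in I(Z)$ is congruent modulo $K$ to a unit times $u^{\xi(h)}$. It vanishes on $Q$, so $\delta(K)\le\xi(h)$. For the equality, suppose $s=\phi_Z(\xi,t)-(n-1)t>0$. Extend $\xi$ so that $s$ and $t$ are integers. Then (\ref{sum}) forces $\sum\mu_\delta=n$ and $\delta(K)\ge s$ for all $\delta$, so $\rho_Z(\xi)\ge s$. The reverse inequality is clear.

Finally, let $\ell$ be any transversal tuple at an $n$-fold point. By \ref{tools}(a),
\begin{equation}\label{crit}
\phi_Z(\xi,t)=nt\iff K\text{ is integral over }(\ell,u^t)\text{ on }Z_P.
\end{equation}
\end{Paragraph}

A {\em model function} is a function on arcs of the form $(\xi(\mathfrak a)-\xi(\mathfrak b))/N$, with $\mathfrak a,\mathfrak b$ non-zero ideals on $V$. Equivalently, it is given by a $\mathbb Q$-Cartier divisor on a blow-up of $V$. Model functions are closed under rational linear combinations, minima and maxima.

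\begin{Lemma}\label{desc}
A homogeneous function $\phi$ that is given by a Cartier divisor on each member of a cover of $V$ is a model function.
\end{Lemma}

\begin{proof}
Take $V'$ and the $S'$ as in \ref{tools}(c). Let $L$ be a finite normal extension of $k(V)$ containing all $k(S)$, and let $V'_L$ be the normalization of $V'$ in $L$. For each embedding of $k(S)$ in $L$, the normalization of $S'$ in $L$ is an open subset of $V'_L$, by Zariski's Main Theorem. These open sets cover $V'_L$. The given divisors glue, because the coefficient along each prime divisor is a value of $\phi$. For the same reason the glued divisor is invariant under $\operatorname{Aut}(L/k(V))$. Its norm to $V'$ defines $[L:k(V)]\phi$.
\end{proof}

\begin{Proposition}\label{model}
The functions $\phi_Z$ and $\rho_Z$ are model functions.
\end{Proposition}

\begin{proof}
For $\phi_Z$ we verify the hypothesis of Lemma \ref{desc}, so we may take $Z$ prime and $V$ affine. Choose a complete intersection of codimension $c$ containing $Z$, and let $\nu$ be its highest multiplicity.

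We first construct, by induction on $k$, a cover by regular schemes $S$, each embedded in a smooth $V$-scheme, such that $M_0,\dots,M_{k-1}$ have projective dimension $\le1$ at every point. Given such a cover, the module $M_k$ is defined over $\cO(S)[\lambda]$, after shrinking the members. Refine the cover by \ref{tools}(c) so that the ideal of coefficients of its zeroth Fitting ideal becomes invertible. Then over each local ring $S'(\lambda)$ one maximal minor of a presentation matrix divides the others. By Cramer's rule the pull-back of $M_k$ is presented by a square matrix. Lemma \ref{bc} completes the inductive step.

Take $k=\nu$. Let $s\in S$ lie over $Z$, and let $\xi$ be a ramified arc centered at $s$. The ring $A'/uA'$ has length $\le\nu$, being a quotient of a complete intersection of multiplicity $\le\nu$ modulo a minimal reduction of the maximal ideal. The number of generators of $M'_\nu$ is the length of its submodule killed by $u$. This is at most the length of the kernel of $u$ on $A'/K^{\nu+1}A'$, which equals the length of the cokernel. So $M'_\nu$ has at most $\nu$ generators, and by Lemma \ref{bc} so does $M_\nu$.

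Hence the fiber cone of $IA$ has dimension $\le1$, and some $\ell_0$ generates a reduction of $IA$. The zero set of $(\ell,\ell_0)$ on $Z_{P(\lambda)}$ is therefore the preimage of $Z$ in $\Spec\cO_{S,s}(\lambda)$. So the intersection $D=Z_{P(\lambda)}\cdot(\ell,\ell_0)$ is proper, and is a divisor on that scheme. For every arc $\xi$ of $\Spec\cO_{S,s}$, the element $\ell_0$ generates a reduction of $KA'$. Thus
$$\phi_Z(\xi)=e\big((\ell_0,\ell,\ell');Z\big)=e(\ell';D)=\xi(D).$$
The components of $D$ come from $S$, and their coefficients are values of $\phi_Z$. So $D$ comes from a divisor on $S$ that does not depend on $s$, as required.

Now apply this to $Z\times0\subset V\times\mathbb A^1_w$ and take coefficients in $w$. We obtain finitely many ideals $\mathfrak a_j,\mathfrak b_j$ on $V$ with
$$N\phi_Z(\xi,t)=\min_j(\xi(\mathfrak a_j)+jt)-\min_j(\xi(\mathfrak b_j)+jt).$$
The supremum in (\ref{max}) is finite. So it is the largest of the values at $t=0$ and at the positive parts of the numbers $(\xi(\mathfrak a_i)-\xi(\mathfrak a_j))/(j-i)$ and $(\xi(\mathfrak b_i)-\xi(\mathfrak b_j))/(j-i)$. Each of these values is a model function of $\xi$.
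\end{proof}

In particular $\phi_Z(\xi,t)$ is continuous and piecewise linear in $t$. Hence $\rho_Z(\xi)\ge t$ is equivalent to $\phi_Z(\xi,t)=nt$.

\section{From the persistence to a Rees algebra}

Write $N\rho_Z(\xi)=\xi(\mathfrak a)-\xi(\mathfrak b)$, with $N$ divisible by $n!$. Let $\pi:\tilde V\to V$ be the normalized blow-up of $\mathfrak{ab}$, and put $\cL=\mathfrak a\mathfrak b^{-1}\cO_{\tilde V}$. This is an ideal, since $\rho_Z\ge0$.

\begin{Proposition}\label{semi}
The line bundle $\cL$ is $\pi$-semiample. Hence there is a Rees algebra $\G_Z$ with $\xi(\G_Z)=\rho_Z(\xi)$ for all arcs.
\end{Proposition}

The second assertion follows from the first, with $J=\pi_*\cL^k$ and $b=kN$ for sufficiently divisible $k$. For the first we check \ref{tools}(e) at each $x\in V$. We may assume that $V=\Spec R$ with $R=\cO_{V,x}$. We may also assume that $x$ is $n$-fold, since otherwise $\cL$ is trivial.

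\begin{Paragraph}{\bf Residue characteristic zero.} Write $\hat R=k[[x',z_1,\dots,z_c]]$, with $(x')$ a reduction of the maximal ideal on $Z$. Then $Z_{\hat R}$ is finite of degree $n$ over $k[[x']]$. Let $F_j(x',z_j)$ be the characteristic polynomial of $z_j$.

Let $\xi$ be a ramified arc centered at $x$. Then $\hat P=k'[[x',z,T]]$, with $k\subset k'$ and with $u$ among the $T$. The subring $\Lambda=k'[[x',T]]$ maps onto $\hat\cO=k'[[u]]$. The kernel is generated by a transversal tuple $\ell$, and $K=(\ell,z-\zeta)$ with $\zeta_j\in\Lambda$. Write $F_j=\sum_ia_{ji}(z_j-\zeta_j)^{n-i}$ with $a_{ji}\in\Lambda$. The powers of $(\ell,u^t)$ are integrally closed. So by (\ref{crit}) and the valuative criterion,
\begin{align*}
\rho_Z(\xi)\ge t&\iff a_{ji}\in(\ell,u^t)^i\text{ for all }i,j\iff F_j\in K_t^n\text{ for all }j\\
&\iff \xi(D^\alpha F_j)\ge(n-|\alpha|)t\text{ for all $j$ and }|\alpha|<n.
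\end{align*}
In the last equivalence, one direction holds because a derivation maps $K_t^i$ into $K_t^{i-1}$. The other is Taylor's formula along the arc.

Thus some ideal $\mathfrak c\subset\hat R$ satisfies $N\rho_Z(\xi)=\xi(\mathfrak c)$ for all arcs centered at $x$. Then $\mathfrak{bc}+\hat\m^i$ and $\mathfrak a\hat R+\hat\m^i$ have the same integral closure for every $i$. Hence so do $\mathfrak{bc}$ and $\mathfrak a\hat R$. On the normal scheme $\tilde V\otimes\hat R$ the ideal $\mathfrak c$ is therefore a reduction of the invertible ideal $\cL$, so it equals $\cL$. By flatness, $\cL$ is generated by its sections over $R$.
\end{Paragraph}

From now on $k(x)$ has characteristic $p>0$. We must show that $\cL$ is semiample on $F=\pi^{-1}(x)$. The sections will be symmetric functions of the leading terms of the branches in \ref{slices}.

\begin{Paragraph}\label{chart}{\bf Step 1. A zero-cycle attached to a chart.} A {\em chart} $(S,P,a)$ consists of:
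\begin{itemize}
\item a ring $S$ as in \ref{pres}, lying over $\tilde V$, with $\m_xS\subset\m_S^2$;
\item a presentation $P$ over $V$, with regular parameters $(y,T)$ such that $I=(y)$;
\item an element $a\in\m_P^2$, equal to a unit times $\prod T_i^{m_i}$, such that $a^N$ generates $\cL S$.
\end{itemize}
Then $\m_x/\m_x^2$ embeds in $I/\m_PI$. A {\em frame} over a field $\kappa\supset S/\m_S$ is a linear map $\theta:I/\m_PI\to\kappa^c$ such that the tangent cone of $Z$ pulls back to the origin under the induced map $\mathbb A^c_\kappa\to T_xV$. Frames form an open subset of an affine space. Passing to a local ring of an affine space over $S$, we may suppose that $\theta$ is rational over $S/\m_S$. Choose generators $I=(\ell,z)$ such that $\theta(\ell)=0$ and $\theta(z)$ is the standard basis. Then $(\ell,T)$ is a reduction of $\m_P$ on $Z_P$.

We claim that {\em $I$ is integral over $(\ell,a)$ on $Z_P$.} Let $m_i>0$ and $\mathfrak p_i=(I,T_i)$. The order of vanishing along $T_i=0$ is an arc of persistence $m_i$, so $(I,a)$ has multiplicity $nm_i$ on $Z$ at $\mathfrak p_i$. Hence $V(\mathfrak p_i)$ has coefficient at least $n$ in $Z_P\cdot(\ell,T_i)$. But $e((\ell,T);Z_P)=n$, so
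\begin{equation}\label{one}
Z_P\cdot(\ell,T_i)=n\,[V(\mathfrak p_i)].
\end{equation}
Thus $(\ell,a)$ and $(I,a)$ have the same minimal primes on $Z_P$, with the same multiplicities. The claim follows from \ref{tools}(a).

Let $\B=\Spec P[Y]/(y-aY)$, and let $Z_\B$ be the strict transform of $Z_P$. The closed fiber $\B_0=V(T)$ is the affine space dual to $I/\m_PI$. By the claim, $Z_\B\cap\B_0$ is finite over the space with coordinates $\ell/a$. So $C=Z_\B\cdot T$ is a proper intersection, and $\theta^*C$ is a zero-cycle on $\mathbb A^c_\kappa$. The preliminary change of $S$ only extends the ground field of $C$.

The cycle $Q^+=Z_\B\cdot(\ell/a)\subset\mathbb A^c_P$ is finite over $P$, and $\theta^*C=Q^+\cdot T$. In particular $Q^+$ has no component in $V(a)$. It therefore pushes forward to $Z_P\cdot\ell$, and $\theta^*C$ has degree $n$. For $1\le j\le c$ write
$$\prod_{q\in\theta^*C}(X-q_j)=X^n+\sum_{k=1}^n\sigma_{jk}X^{n-k},\qquad s_{jk}=\sigma_{jk}^N\,a^{kN}\in\cL^k\otimes\kappa,$$
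where the product is over geometric points, with multiplicities. Multiplying $a$ by a unit does not change $s_{jk}$.
\end{Paragraph}

\begin{Paragraph}\label{change}{\bf Step 2. Change of chart.} Let $S\to S'$ be an injective local map of charts over $\tilde V$, lifted to an essentially smooth map $P\to P'$. We claim that {\em a frame of the second chart and its restriction to the first give the same $s_{jk}$.}

After rescaling, $a-a'\in I'\cap\m_{P'}^2=\m_{P'}I'$. So near the closed fiber $\B'$ can be formed with $a$ in place of $a'$, and the coordinates on that fiber do not change. Then $\B'$ is cut out by the elements $y'-aY'$ in an affine space over $\B\otimes_PP'$. Let $\tilde Z$ be the flat pull-back of $Z_\B$ to this affine space.

Near the closed fiber, $(y'-aY',T')$ is the ideal generated by $\m_{P'}$. That ideal is also generated by $T$ and regular parameters of $P'/\m_PP'$. So $\tilde Z\cdot(y'-aY',T')$ is a proper intersection, equal to the pull-back of $C$ under $\B'_0\to\B_0$. In particular $\tilde Z\cdot(y'-aY')$ has no component in $V(a)$ near the closed fiber, so it equals $Z_{\B'}$ there. Hence $C'$ is the pull-back of $C$, which proves the claim.
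\end{Paragraph}

\begin{Paragraph}\label{fam}{\bf Step 3. Families of charts.} Blow up $\m_x$ on $\tilde V$, extract roots locally, and apply \ref{tools}(c). We get a cover of $\tilde V$ by regular schemes $S$ with $\m_x\cO_S=(g^2)$ and $\cL\cO_S=(a_0^{2N})$. Here $a_0$ is a unit times a monomial in equations $T_i$ of the components $D_i$ of a simple normal crossings divisor. Since $\rho_Z>0$ over $x$, the preimage of $x$ is a union of some of the $D_i$. From now on we consider only these. Embed $S$ in a smooth affine $V$-scheme $\Spec\mathbf P$ with $I/I^2$ free, and lift $a_0^2$ to a monomial expression $a$. This gives a chart at each point of each $D_i$.

Let $D_i^\dagger$ be the scheme of frames over $D_i$, which is regular. We claim that {\em the $\sigma_{jk}$ are regular functions on $D_i^\dagger$.} Work at one of its points, with $(\ell,z)$ adapted to the tautological frame. By (\ref{one}), $Q^+\cdot T_i$ is a cycle in affine $c$-space over the local ring of $D_i^\dagger$. It is finite over that ring, and all its components are dominant. Its push-forward by the $j$-th coordinate is thus the divisor of a monic polynomial. Finite push-forward commutes with intersection by the remaining parameters. So this polynomial specializes to the one in Step 1. Its formation commutes with localization, and the claim follows.
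\end{Paragraph}

\begin{Paragraph}\label{frames}{\bf Step 4. A coherent choice of frames.} Fix a point $f_0\in F$ and an arc $\xi_0$ centered there. After an extension, $\xi_0$ is ramified, $t=\rho_Z(\xi_0)\ge2$ is an integer, and $\phi_Z(\xi_0,\cdot)$ is affine on $[t,t+2]$. With a presentation $P_0$ and $a=u^t$, it is a chart. Take $\ell$ general and write $K=(\ell,z)$.

The right side of (\ref{sum}) is a concave function of a real variable. It agrees with an affine function at $t$, $t+1$ and $t+2$, so no $\delta(K)$ lies strictly between $t$ and $t+2$. Since $t\le\min\delta(K)<t+1$, some $\delta(K)$ equals $t$. That branch gives a non-zero point of $\theta^*C$. Fix $j,k$ with $s_{jk}\ne0$.

The maximal ideal of $\cE_0=P_0/((\ell,u)+\m_{P_0}^2)$ has square zero and basis $z$. Choose a flat local extension $\cE_0\to\cE$ with $\m_\cE=\m_{\cE_0}\cE$ and with algebraically closed residue field $\Omega$ \cite[$0_{\rm III}$, 10.3.1]{EGA}. It is an algebra over the Witt ring $\mathbf W(\Omega)$. For a perfect $\Omega$-algebra $B$ put
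$$\cE_B=\cE\otimes_{\mathbf W(\Omega)}\mathbf W(B).$$
This $R$-algebra is a square-zero extension of $B$ by $B^c$, functorial in $B$.

For any chart and any algebraically closed $\kappa\supset\Omega$, a local $R$-algebra map $P\to\cE_\kappa$ restricts to a map $\theta:I/\m_PI\to\kappa^c$. This is a frame, because on $\m_x/\m_x^2$ it agrees with the frame of $\xi_0$.

Suppose that two charts with such maps $P_1,P_2\to\cE_\kappa$ are dominated by one arc over $\tilde V$, whose residue field embeds compatibly in $\kappa$. Then {\em they give the same $s_{jk}$.} Indeed, the arc is a chart whose presentation is a localized polynomial ring over $P_1\otimes_RP_2$. The two maps extend to one map from this ring to $\cE_\kappa$, and Step 2 applies.
\end{Paragraph}

\begin{Paragraph}{\bf Step 5. Descent.} Let $B$ be the perfection of $\cO(D_i)\otimes_{k(x)}\Omega$. By smoothness, $\mathbf P\to B$ lifts to $\cE_B$. This gives a map $\Spec B\to D_i^\dagger$. By Step 3 we obtain a section $s_{jk}$ of $\cL^k$ on $\Spec B$.

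Choose $V'\to\tilde V$ over which the strict transforms $S'$ are flat, and let $F'$ be the fiber of $V'$ over $x$. The schemes $D_i\times_SS'$ form an $h$-cover of $F'$. By flatness, each point of $S_1'\times_{V'}S_2'$ lies on a dominant component, so it is the center of an arc. By Step 4 our sections agree at every geometric point of the overlaps, where we may enlarge $\kappa$ as needed. Perfect schemes are reduced, so by \ref{tools}(d) the sections descend to the perfection of $F'_\Omega$. An extension of $\xi_0$ lifts to some $S$. By Step 4 again, the descended section is non-zero at a point over $f_0$.

A power of this section is defined on $F'_\Omega$, and is an $\Omega$-linear combination of sections on $F'$. The map $F'\to F$ has geometrically connected fibers, since $\tilde V$ is normal. Its Stein factorization is then a finite universal homeomorphism onto $F$. So a further $p$-power of each section descends to $F$. We have found a section of a power of $\cL|_F$ that does not vanish at $f_0$. As $f_0$ was arbitrary, Proposition \ref{semi} is proved. \qed
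\end{Paragraph}

\section{Persistence and permissible monoidal transformations}

Say that a Rees algebra $\cH$ {\em matches} $Z$ if
$$\xi_t(\cH)\ge t\iff\rho_Z(\xi)\ge t$$
for all arcs $\xi$ and integers $t\ge1$. The case $t=1$ says that $\Sing\cH$ is the $n$-fold locus of $Z$. Matching is preserved by smooth pull-back, because a presentation over the source is also one over the target.

\begin{Proposition}\label{blow}
Suppose that $\cH$ matches $Z$, and let $V'\to V$ be the blow-up of a regular center $Y\subset\Sing\cH$. Then the transform $\cH'$ matches the strict transform $Z'$.
\end{Proposition}

\begin{proof}
By \ref{tools}(b), $Z'$ has multiplicity at most $n$. Let $\xi$ be an arc centered on the exceptional divisor. By homogeneity we may take $t\ge2$ and $\xi$ ramified over $V'$. Let $P$ be a presentation over $V$.

Write $I(Y)P=(w,v,z)$, with $w$ general and the tuples $v,z$ in $K$. If $\operatorname{codim}Y>c$, we arrange by \ref{tools}(b) that $z$ has length $c$ and is integral over $(w,v)$ on $Z_P$. Write $w=\epsilon u^{\xi(w)}+y_1$, with $\epsilon$ a unit and $y_1\in K$. Since $\xi(w)\ge2$, we can complete to minimal generators $K=(v,z,y)$. Put $v'=v/w$ and $z'=z/w$. The local ring $P'$ of $P[v',z']$ with parameters $(v',z',y,u)$ is a presentation over $V'$, with kernel $K'=(v',z',y)$.

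Let $\eta$ be the generic arc of $(\xi,t)$ over $V'$. Over $V$ it has presentation $P(\lambda)$, with kernel generated by
$$\bar v=v-\lambda wu^t,\qquad \bar z=z-\lambda wu^t,\qquad \bar y=y-\lambda u^t,$$
where each entry has its own indeterminate. Modulo $\bar y$, the element $w$ is a unit times $u^q$, where $q=\eta(w)$.

Form $\eta_{t+q}$ over $V$. It takes the value $1$ on $u$, and the residues of $(v',z',y)/u^t$ are the indeterminates $\lambda$. So its restriction to $P'$ is $\xi_t$, and $\xi_t(\cH')=\eta_{t+q}(\cH)-q$. It therefore suffices to prove
\begin{equation}\label{step}
\rho_{Z'}(\xi)\ge t\iff\rho_Z(\eta)\ge t+q.
\end{equation}
If $\operatorname{codim}Y=c$, then $Z=nY$ near $Y$. Both sides are false, the right one by (\ref{max}). So assume $\operatorname{codim}Y>c$.

The tuple $(\bar v,\bar y)$ is transversal, because $(\bar v,\bar y,u)$ contains $(w,v)$. So $Q=Z\cdot(\bar v,\bar y)$ satisfies $e(u;Q)=n$. Put $\bar v'=\bar v/w$ and $\bar z'=\bar z/w$. In the chart $\Spec P(\lambda)[v',z']$, the set $Z'\cap V(\bar v')$ is finite over $P(\lambda)$. Hence $Q'=Z'\cdot(\bar v',\bar y)$ has no component in $V(u)$. It is thus the strict transform of $Q$, and $Q'\cdot u$ has total degree $n$.

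Suppose the left side of (\ref{step}) holds. By (\ref{gen}) it holds for $\eta$. The center of $\eta$ is $n$-fold for $Z'$, so it is the only point of $Q'\cdot u$, and $(\bar v',\bar y)$ is transversal there. By (\ref{crit}), $\bar z'$ is integral over $(\bar v',\bar y,u^t)$ at that point. Let $\delta$ be any valuation on a component of $Z_{P(\lambda)}$, centered at the closed point. If $\delta(\bar v)\le\delta(w)$, then $\delta(\bar z)\ge\delta(\bar v)$. Otherwise $\delta$ is centered at the point just described, and $\delta(\bar z)\ge\delta((\bar v,w\bar y,wu^t))$. Since $w\in(\bar y,u^q)$, it follows that $\bar z$ is integral over $(\bar v,\bar y,u^{t+q})$. This is the right side.

Conversely, suppose the right side holds. Then $z'/u^t$ is integral on every branch of $Q$. So all these branches lift to the chart $\Spec P'[K'/u^t]$ of the blow-up of $K_t'$, extended by $\lambda$. Let $C'$ be the intersection of the strict transform of $Z'$ with $u=0$ in this chart. The generic fiber of the linear projection of $C'$ by $(v',y)/u^t$ is cut by $u$ on the lift of $Q$. So it has degree $n$, and $\deg C'\ge n$. Now $\phi_{Z'}(\xi,t)$ is the degree of the exceptional divisor of $K'_t$ on $Z'$, whose part in this chart is $tC'$. Hence $\phi_{Z'}(\xi,t)\ge nt$, which is the left side.
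\end{proof}

\begin{Paragraph}\label{endrep}{\it Proof of Theorem \ref{rep}.} By Proposition \ref{semi} and (\ref{gen}), $\G_Z$ is saturated and matches $Z$. By Proposition \ref{blow}, it does so along every local sequence.

It remains to check the type at an $n$-fold point $x$. Take a point of $\mathbb P(T_xV)$ outside the tangent cone of $Z$. Choose $h\in I(Z)$, of order $k$, whose initial form does not vanish there. Choose an arc $\xi$ centered at that point of the blow-up of $x$, and put $s=\xi(\m_x)$. A branch with $\delta(K)>s$ would have $\delta(h)=ks$, whereas $h$ vanishes on it. This applies to all ramified extensions of $\xi$, so $\xi(\G_Z)\le s$. Thus some initial form of degree $b$ of $J$ does not vanish at the chosen point. So the cone defined by these forms lies in the tangent cone of $Z$, which has codimension $c$. \qed
\end{Paragraph}

\part{Main Theorem and inductive invariants}

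\section{Main Theorem \ref{main}}

\begin{Paragraph}\label{order}{\bf The order in codimension $m$.} Let $\G\sim\cO_V[JW^b]$. Locally choose generators $\psi_j$ of $J$, and form the generic elements $g_i=\sum_j\lambda_{ij}\psi_j$ for $0\le i\le m$. They are functions on an affine space $V^*$ over $V$. Let $x^*$ be the generic point of the fiber over $x$. For $x\in\Sing\G$ define
$$\ord^{[m]}_\G(x)=\frac{\mult_{x^*}V(g_0,\dots,g_m)}{b^{m+1}}\quad\text{if }\operatorname{ht}J_x>m,$$
and $\ord^{[m]}_\G(x)=\infty$ otherwise.

Cutting by generic elements of $\m_x$, we see that the numerator is the Samuel multiplicity of $J$ on a generic regular section of dimension $m+1$. So $\ord^{[m]}_\G$ depends only on the integral closure of $\G$. It commutes with smooth morphisms. For $m=0$ it is Hironaka's order function $\nu_x(J)/b$.
\end{Paragraph}

\begin{Paragraph}\label{elim}{\bf Elimination algebras.} Let $\beta:V\to V'$ be a flat morphism of regular schemes whose fiber is regular of dimension $m$ at $x\in\Sing\G$. Call $\cR$, possibly zero, an {\em elimination algebra at $x$} if, \'etale locally,
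\begin{equation}\label{split}
\G\sim\cO_V[f_1W^b,\dots,f_mW^b]\odot\beta^*\cR,
\end{equation}
where the initial forms of degree $b$ of the $f_i$ form a system of parameters on the tangent space of the fiber.

This includes the elimination algebras of \cite{BV}. For $m=1$, \cite[8.8]{BV} gives (\ref{split}) with the relative derivatives of a monic polynomial $f=\prod(z-Y_i)$ as extra generators. They can be omitted, because each $z-Y_i$ is integral over the graded algebra generated by $f$ and the symmetric functions of the $Y_i-Y_j$. For general $m$ one iterates. By \cite[Theorem 9.1]{BV}, the form (\ref{split}) persists under permissible blow-ups.
\end{Paragraph}

\begin{Paragraph}{\bf The satellite function.} Consider a local sequence $(V,\G)\leftarrow\dots\leftarrow(V_s,\G_s)$. To the exceptional divisor $H$ over an irreducible center attach the number $a_H$, equal to the value of $\ord^{[m]}-1$ at the generic point of that center. Strict transforms and pull-backs of $H$ keep this number. On $\Sing\G_s$ put
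$$\word^{[m]}_s(x)=\ord^{[m]}_{\G_s}(x)-\sum_{H\ni x}a_H.$$
\end{Paragraph}

\begin{Theorem}[Main Theorem]\label{main}
Let $V$ be an excellent regular scheme of finite dimension, and let $\G$ be a Rees algebra of type $\ge m$ on $V$. Consider a sequence of permissible blow-ups $(V,\G)\leftarrow\dots\leftarrow(V_s,\G_s)$.
\begin{enumerate}
\item[(i)] The algebra $\G_s$ has type $\ge m$, and $\ord^{[m]}_{\G_s}$ is upper semi-continuous. If $\cR$ is any elimination algebra of $\G_s$ at $x$, for any projection $\beta$ as in \ref{elim}, then
$$\ord_{\beta(x)}\cR=\ord^{[m]}_{\G_s}(x).$$
\item[(ii)] If $\G$ is saturated, the set $\{\ord^{[m]}_\G=\infty\}$ is open and closed in $\Sing\G$, and is regular of codimension $m$. After it is blown up, no singular point lies over it.
\end{enumerate}
Assume now that $\ord^{[m]}_\G$ is finite.
\begin{enumerate}
\item[(iii)] The function $\word^{[m]}_s$ is upper semi-continuous, with values in $b^{-m-1}\mathbb Z_{\ge0}$. It does not increase under a permissible blow-up along whose center it is constant.
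\item[(iv)] Suppose that its maximum $\omega$ is positive. There is a unique saturated algebra $\widetilde\G$ on $V_s$ whose singular locus is $\{\word^{[m]}=\omega\}$, and remains so along all its local sequences. It has type $\ge m+1$.
\item[(v)] Suppose that $\G$ is saturated or $m=0$, and that $\word^{[m]}_s(x)=0$. Let $h_i$ be equations of the exceptional divisors through $x$, and let $a_i$ be their numbers. Then for suitable $b$, in an \'etale neighborhood of $x$,
$$\G_s\sim\cO\big[f_1W^b,\dots,f_mW^b,\ \textstyle\prod_ih_i^{ba_i}\,W^b\big].$$
Here each $f_j$ has order $b$, and the initial forms of the $f_j$ and the $h_i$ form a regular sequence.
\end{enumerate}
\end{Theorem}

Part (i) contains \cite[Theorem 10.1]{BV}. It does not require $\G$ to be differential, or $\beta$ to be lifted from $V$. It also shows that $\word^{[m]}$ is the first satellite function of \cite{BV} in dimension $d-m$, where $d=\dim V$. As in that paper, we say that $\G_s$ is in the {\em monomial case} if $\word^{[m]}_s$ vanishes on $\Sing\G_s$.

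\section{Proof of Theorem \ref{main}}

\noindent{\bf The strategy.} We identify the satellite function with the multiplicity of a cycle on $V_s^*$, and apply Theorem \ref{rep} to that cycle. We may take $V$ affine. We keep the names $g_i$ for the weighted transforms, which are generic elements of $J_s$, and put $X_s=V(g_1,\dots,g_m)$.

To return from $V^*$ to $V$, let $\cH=\cO[\mathfrak hW^k]$ be an algebra on an open subset of $V^*$. Extend $\mathfrak h$ to $V^*$, and let $\cH^\flat$ be the algebra on $V$ generated in degree $k$ by the coefficients of its elements. The order of a polynomial at $x^*$ is the least order at $x$ of its coefficients. So $x\in\Sing\cH^\flat$ if and only if $x^*\in\Sing\cH$, and this remains true along local sequences.

\begin{Lemma}\label{satex}
An algebra of type $\ge m\ge1$ is weakly equivalent to a saturated algebra of type $\ge m$, which we call its saturation.
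\end{Lemma}

\begin{proof}
The divisor $Z$ of $g_0$ has multiplicity $\le b$ on an open set containing all points $x^*$. Apply Theorem \ref{rep} there with $n=b$. Then $\G_Z^\flat$ is weakly equivalent to $\G$. It is saturated, because extending an arc from $\cO$ to $\cO(\lambda)$ commutes with forming $\xi_t$. By Lemma \ref{sat}(ii) these local algebras glue, and their integral closure contains $\G$.
\end{proof}

\begin{Lemma}\label{trans}
Along any local sequence, let $x\in\Sing\G_s$, and let the $h_i$ be equations of the exceptional divisors through $x$. Then $g_1,\dots,g_m$ have order $b$ at $x^*$, and the initial forms of $g_1,\dots,g_m$ and the $h_i$ form a regular sequence.
\end{Lemma}

\begin{proof}
For $s=0$ this is the hypothesis on the type, and it is preserved by smooth morphisms. Let $x'$ be a singular point over a point $x$ of a center $Y$. Choose parameters $(v,y)$ at $x$ that include the $h_i$, with $I(Y)=(v)$. The initial forms of the $g_j$ involve only $v$.

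Take the transformed $g_j$, the exceptional equations through $x'$ and the remaining $y$. By induction they cut out a complete intersection of degree $b^m$ in the projective fiber over $x^*$. Its multiplicity at $x'^*$ is at most $b^m$. But the multiplicity of a complete intersection is at least the product of the orders of its equations, with equality only if their initial forms are a regular sequence. Since the $g_j$ have order $\ge b$, the lemma follows.
\end{proof}

\begin{Paragraph}{\it Proof of (i).} The type is preserved by Lemma \ref{trans}. For a closed set in $V_s^*$, the set of $x$ such that it contains $x^*$ is closed. So semi-continuity follows from \ref{tools}(b).

In (\ref{split}) we may take $\cR\sim\cO_{V'}[J_0W^b]$ and $J_s=(f_1,\dots,f_m)+J_0\cO$. By row operations,
$$(g_0,\dots,g_m)=(r_0,\ f_1+r_1,\dots,f_m+r_m),$$
with $r_i$ generic elements of $J_0$. Modulo the initial forms of the $f_i+r_i$, the graded ring at $x^*$ is finite and free over the graded ring of $V'$ at $\beta(x)$, with scalars extended. If $J_0\neq0$, the initial form of $r_0$ is therefore a non-zero-divisor on it. So the multiplicity is $b^m\nu(J_0)$, as required. If $J_0=0$, both orders are infinite. \qed
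\end{Paragraph}

\begin{Paragraph}{\it Proof of (ii).} If the order at $x$ is infinite, a component $Y$ of $V(J)=\Sing\G$ of codimension $\le m$ passes through $x$. Its preimage $Y^*$ is a component of $X_0$, with coefficient at least $b^m$. Since $\mult_{x^*}X_0=b^m$, we get $X_0=b^mY^*$ near $x^*$ and $\mult_xY=1$. So $Y$ is regular at $x$, and $\Sing\G=Y$ near $x$. The initial forms of $g_1,\dots,g_m$ have no common zero on the fibers $\mathbb P^{m-1}$ of the blow-up of $Y$. \qed
\end{Paragraph}

\begin{Paragraph}\label{iii}{\it Proof of (iii).} We argue along any local sequence, near the points $x^*$ with $x$ singular. By Lemma \ref{trans}, $X_s$ has no exceptional component. So the order stays finite, and $\Delta_s=X_s\cdot g_0$ is defined. Write
$$\Delta_s=Z_s+\sum_H\Gamma_H.$$
Here $Z_s$ is the strict transform of $\Delta_0$, and $\Gamma_H$ is the strict transform of the part of $\Delta$ that lay in $H$ when $H$ was created. We claim that
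\begin{equation}\label{word}
\word^{[m]}_s(x)=b^{-m-1}\mult_{x^*}Z_s.
\end{equation}
Then (iii) follows from \ref{tools}(b).

When $H$ is created over a center $Y$, the cycle $X\cdot H=\sum\mu_CC$ is a flat family of projective complete intersections over $Y^*$. Let $\deg C$ be the degree of the generic fiber of $C$. Then $\sum\mu_C\deg C=b^m$, and $\mult C\le\deg C$ at every point. At a singular point of $H$ the multiplicity of $X\cdot H$ is $b^m$, by Lemma \ref{trans}. Hence
\begin{equation}\label{deg}
\mult_{x^*}C=\deg C\quad\text{for all $C$ and all singular $x\in H$.}
\end{equation}
This persists for the strict transforms. A later center meets $H$ in a regular subscheme, along which each $C$ is equimultiple by (\ref{deg}). So $\mult C\le\deg C$ persists by \ref{tools}(b). By Lemma \ref{trans}, $X\cdot H$ acquires no new component and keeps multiplicity $b^m$, which forces equality.

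The cycle $\Gamma_H$ is a combination of the $C$. So its multiplicity at singular points of $H$ is $\deg\Gamma_H$. To compute this degree, localize at the generic point $y$ of $Y$, and cut $X$ down to a curve by generic elements of $\m_y$. The intersection number of this curve with $g_0$ is $b^{m+1}\ord^{[m]}(y)$. On the blow-up it splits as $\deg\Gamma_H+b\cdot b^m$. Therefore $\deg\Gamma_H=b^{m+1}a_H$, and (\ref{word}) follows. \qed
\end{Paragraph}

\begin{Paragraph}{\it Proof of (iv).} Put $n=b^{m+1}\omega$, and work over an affine open subset of $V_s$. The cycle $Z_s$ has codimension $m+1$. It has multiplicity $\le n$ on an open set containing $x^*$ for all singular $x$. By Theorem \ref{rep} and (\ref{word}), the algebra $\G_s\odot\G_{Z_s}^\flat$ has the required singular locus along all its local sequences. It has type $\ge m+1$, because its initial ideal extends to one containing that of $\G_{Z_s}$. Take its saturation. By Lemma \ref{sat}(ii) the local saturations glue, and the result is unique. \qed
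\end{Paragraph}

\begin{Paragraph}{\it Proof of (v).} For $m=0$, the function $\word^{[0]}_s$ is the order of the non-exceptional factor of $J_s$, divided by $b$, and there is nothing to prove. Let $\G$ be saturated. Choose $b$ so that all $ba_i$ are integers, and put $M=\prod h_i^{ba_i}$. By (\ref{word}), $\Delta_s=\sum\Gamma_{H_i}$ at $x^*$.

We first show that $M$ is integral over $J_s$. Let $\xi$ be a sufficiently ramified arc centered at $x^*$. At each stage of the sequence put $t=\xi(\G_i)$, which we may assume is an integer. We construct a presentation over $V_i^*$ and a regular quotient $\Sigma$ of it, with parameters $(z_1,\dots,z_m,u)$, such that:
\begin{itemize}
\item the arc is $z=0$, and $J_i\Sigma\subset(z,u^t)^b$;
\item modulo $u$, the initial forms $G_j(z)$ of degree $b$ of $g_1,\dots,g_m$ are a system of parameters;
\item each exceptional equation is a unit times a power of $u$ in $\Sigma$.
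\end{itemize}
At stage zero, saturation gives $J\subset K_t^b$, and we cut by general elements of $K$.

Suppose the next center $Y$ has $q=\xi(I(Y))>0$. Then $q<t$, and $I(Y)\Sigma\subset(z,u^q)$. Consider the linear forms defined by $I(Y)$ on the fiber cone of $(z,u^q)$. The $G_j$ are polynomials in these forms, and one of the forms involves $u^q$. So they have no common zero other than the origin, and $I(Y)\Sigma=(z,u^q)$. Hence the local ring of $\Sigma[z/u^q]$ at the arc is a quotient of the blown-up presentation. It has the three properties, with $t-q$ in place of $t$.

At stage $s$ write $\Sigma=P/(\ell)$. On $H_i$ the tuple $\ell$ cuts out $\xi(h_i)$ times the regular scheme $\Spec\Sigma/u$. So $e(\ell;C)\ge\xi(h_i)\deg C$ for each component $C$ of $X_s\cdot H_i$, by (\ref{deg}). Since $e(\ell;X_s\cdot H_i)=b^m\xi(h_i)$, all these are equalities. Therefore
$$b^{m+1}\sum a_i\xi(h_i)=e(\ell;\Delta_s)=\operatorname{length}\Sigma/(g_0,\dots,g_m)\ge e\big((z,u^t)^b\big)=b^{m+1}t.$$
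Thus $\xi(M)\ge\xi(J_s)$, as claimed.

So $J'=(g_1,\dots,g_m,M)$ lies in $\overline{J_s}$. By Lemma \ref{trans} its cycle has multiplicity $b^{m+1}\sum a_i$, which is also that of $\Delta_s$. Outside $V(J_s)$ the scheme $V(g_0,\dots,g_m)$ is smooth over $V_s$, so it has no exceptional component there. Hence $\Delta_s=\sum e((J_s)_{\mathfrak p})[V(\mathfrak p)]$, summed over the primes of height $m+1$ that contain $J_s$. The cycle of $J'$ is at least this one, so the two are equal. By \ref{tools}(a), $J'$ is a reduction of $\overline{J_s}$ near $x^*$. Finally, restrict to a section of $V^*_s$ through a general point of the fiber, defined over an \'etale neighborhood of $x$. \qed
\end{Paragraph}

\section{Stratification of the singular locus by regular strata}

\begin{Theorem}\label{strat}
Let $\G$ be a Rees algebra on an excellent regular scheme $V$ of finite dimension. There is an upper semi-continuous function $\gamma_\G$ on $\Sing\G$, taking finitely many values among the lexicographically ordered sequences in $\mathbb Q\cup\{\infty\}$, such that:
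\begin{enumerate}
\item[(i)] its level sets are regular and locally closed;
\item[(ii)] it commutes with smooth morphisms;
\item[(iii)] if $V$ is smooth of dimension $d$ over a perfect field and $\G$ is differential, its first $d$ entries at closed points form the function of \cite[Theorem 13.1]{BV}.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $x\in\Sing\G$ and $\G^{0}=\G$. Suppose that $\G^j$, of type $\ge j$, is defined near $x$, and put $\omega_j=\ord^{[j]}_{\G^j}(x)$. If $\omega_j$ is finite, restrict to the open set where it is the maximum. Let $\G^{j+1}$ be the algebra given by Theorem \ref{main}(iv) with $s=0$. We reach $\omega_r=\infty$ for some $r\le\dim\cO_{V,x}$. Put
$$\gamma_\G(x)=(\omega_0,\dots,\omega_{r-1},\infty,\infty,\dots).$$
By uniqueness, $\G^j$ depends only on $\G$ and $(\omega_0,\dots,\omega_{j-1})$, and commutes with smooth morphisms. Each order function takes finitely many values, so $\gamma_\G$ does too. Near $x$ we have $\gamma_\G\le\gamma_\G(x)$, with equality exactly on $\Sing\G^r$. This set is regular by Theorem \ref{main}(ii). So (i) and (ii) hold.

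For (iii), the function of \cite{BV} lists the orders of algebras $\cR_j$ in dimension $d-j$. Here $\cR_0=\G$. The algebra $\cR_{j+1}$ is an elimination algebra of the differential algebra $\mathcal D_j$ generated by the twist of $\cR_j$ by its order. Assume that $\cR_j$ is an elimination algebra of $\G^j$ in the sense of \ref{elim}. Its order is then $\omega_j$, by Theorem \ref{main}(i).

The algebra $\G^j\odot\beta^*\mathcal D_j$ is saturated by Lemma \ref{sat}(iii). Since (\ref{split}) persists along local sequences, it represents $\{\word^{[j]}=\omega_j\}$. So it is $\G^{j+1}$. As $\cR_j\subset\overline{\mathcal D_j}$, applying (\ref{split}) to $\mathcal D_j$ shows that $\cR_{j+1}$ is an elimination algebra of $\G^{j+1}$. Both constructions stop when $\Sing\mathcal D_j$ has codimension one.
\end{proof}

\part{Epilogue and example}

\section{Reduction to the monomial case}

A {\em resolution} of a basic object is a sequence of permissible blow-ups after which the singular locus is empty. The hypotheses below concern basic objects on schemes obtained from $V$ by blowing up regular centers.

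\begin{Theorem}\label{red}
Let $(V,\G,E)$ be a basic object on an excellent regular scheme of finite dimension.
\begin{enumerate}
\item[(a)] Suppose that $\G$ has type $\ge m$ and that $\ord^{[m]}_\G$ is finite. If basic objects of type $\ge m+1$ have resolutions, then a sequence of permissible blow-ups resolves $\G$ or brings it to the monomial case.
\item[(b)] With no hypothesis, there is a canonical finite sequence of permissible blow-ups, compatible with surjective smooth morphisms, that ends in one of two ways. Either it is a resolution, or an auxiliary algebra reaches the monomial case, in the form of Theorem \ref{main}(v). The singular locus of that algebra lies in that of the transform of $\G$.
\item[(c)] If algebras in the monomial case have resolutions, then so does $(V,\G,E)$.
\end{enumerate}
\end{Theorem}

Part (a) is the statement given in \cite[Part 5]{BV} over perfect fields.

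\begin{proof}
For (a), a resolution of $\widetilde\G$ lowers the maximum of $\word^{[m]}$. This can happen only finitely often.

For (b) we define a procedure $\mathsf P_m$, modeled on the second satellite function of \cite[Section 2]{BV}. Its input is a saturated algebra of type $\ge m$, or any algebra if $m=0$. First blow up the locus where $\ord^{[m]}$ is infinite, which is empty for $m=0$. Then repeat the following while the singular locus is non-empty.
\begin{enumerate}
\item[1.] If $\max\word^{[m]}=0$, stop the whole construction. Otherwise form $\widetilde\G$, and call the divisors present at this moment {\em old}.
\item[2.] Let $k$ be the largest number of old divisors through a point of $\Sing\widetilde\G$. Let $I_k$ be the product of the ideals of the $k$-fold intersections of old divisors, with $I_0=0$. Apply $\mathsf P_{m+1}$ to the saturation of $\widetilde\G\odot\cO[I_kW]$.
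\item[3.] Replace $\widetilde\G$ by its transform. Repeat 2 until $\Sing\widetilde\G=\emptyset$.
\end{enumerate}
A completed call in 2 lowers $k$ or resolves $\widetilde\G$. Resolving $\widetilde\G$ lowers $\max\word^{[m]}$. An algebra of type $>\dim V$ has no singular point. So $\mathsf P_m$ is finite, by descending induction on $m$. We apply $\mathsf P_0$ to $\G$.

It remains to check normal crossings. Each center $Y$ arises at the start of a call of some $\mathsf P_{m+1}$. It is regular of codimension $m+1$, and it lies in $\Sing\widetilde\G$. Locally it is contained in every old divisor that it meets. Let $h_1,\dots,h_j$ be equations of the other divisors through a point of $Y$. By Lemma \ref{trans} for $\widetilde\G$, the linear parts of $I(Y)$ and of the $h_i$ generate an ideal of height at least $m+1+j$. So $Y$ is transversal to these divisors, and is permissible.

For (c), resolve the monomial algebra in 1 instead of stopping.
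\end{proof}

Let $X\subset V$ be a reduced closed subscheme of pure positive codimension and highest multiplicity $n$. Apply the above to the algebra $\G_X$ of Theorem \ref{rep}. We obtain a canonical stratification of the $n$-fold locus of $X$ by regular strata. The problem of lowering $n$ by blow-ups in regular equimultiple centers reduces to the monomial case.

\begin{Example}
We take the final example of \cite{BV} and replace the eliminated variable by the prime $2$. Let $V$ be the spectrum of $\mathbb Z[x,y]_{(2,x,y)}$, and put
$$q=y^3+x^2,\qquad f=4+yq^2,\qquad X=V(f).$$
At the closed point the tangent cone is the double plane defined by the initial form of $2$. No smooth projection is transversal to it, since $2$ vanishes on the fiber. We claim that
$$\G_X\sim\cO_V[fW^2,\ q^2W].$$
By (\ref{gen}), $\rho_X(\xi)\ge t$ means $f\in K_t^2$. After extending $\xi$ we can write $y=-s^2+y_1$, with $s\in P$ and $y_1\in K$. Then
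$$f=(2-sq)(2+sq)+y_1q^2.$$
Suppose $\xi(f)\ge2t$. Changing the sign of $s$ if necessary, we have $2-sq\in K_t$. If also $\xi(q^2)\ge t$, then $4=f-yq^2\in K_t$. So $2+sq\in K_t$ and $f\in K_t^2$.

Conversely, suppose $f\in K_t^2$. Then $\xi(f)\ge2t$, and $\partial_yf=q^2+6y^3q$ lies in $K_t$. Modulo $2-sq$ this element is $q^2(1+3y^3s)$. The last factor divides the unit $1+9y^7$ in $\cO$, so $\xi(q^2)\ge t$. This proves the claim.

The double locus is thus the cuspidal curve $\Gamma=V(2,q)$, which is not regular. With $J=(f,q^4)$ and $b=2$, the cycle of $J$ is $8\Gamma$. So $\ord^{[1]}=2\mult\Gamma$. Hence $\gamma=(1,2,\infty,\dots)$ at the generic point of $\Gamma$, while $\gamma$ begins with $(1,4)$ at the closed point. The closed point is the maximum stratum, and it is the first center.
\end{Example}

\end{document}
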